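# Beating List Scheduling for Precedence Constrained Unit Jobs on Any Number of Machines

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider scheduling $n$ unit-size jobs with precedence constraints on $m$ identical machines to minimize the makespan. Graham's list scheduling has ratio $2-1/m$, and the best polynomial-time ratio known for general $m$ is $2-7/(3m+1)$. The problem has recently been solved exactly for every fixed $m$. However, the exponent of $n$ in the running time grows with $m$, as it must unless $\mathrm{FPT}=\mathrm{W}[2]$.

We give a deterministic $(2-\Omega(k/m))$-approximation with running time $2^{O(k)}n^{O(1)}$, for every $k\le m/3$. In particular, a ratio $2-\delta$ with an absolute constant $\delta>0$ can be achieved in time $2^{O(m)}n^{O(1)}$. We also give a randomized polynomial-time algorithm with ratio $2-\Omega(1/m^{1-\alpha})$ for an absolute constant $\alpha>0$. Both results extend to preemptive jobs of arbitrary sizes.

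The algorithms rest on a structure theorem. Unless Graham's bound is already better than $2$, a constant fraction of the jobs lies in disjoint pieces of the instance, each of which can be improved without recursion.

## 1 Introduction

In precedence constrained scheduling with unit jobs, the input is a set $J$ of $n$ jobs, a strict partial order $\prec$ on $J$, and a number $m$ of identical machines. A schedule puts each job in one of the time slots $1,2,\dots$. A slot holds at most $m$ jobs, and $u$ gets an earlier slot than $v$ whenever $u\prec v$. We want to minimize the makespan, which is the last slot used. In three-field notation this is $P|\mathrm{prec},p_j=1|C_{\max}$.

Graham [Gra66] proved that list scheduling has ratio $2-1/m$. Lam and Sethi [LS77] obtained $2-2/m$ for the algorithm of Coffman and Graham [CG72], and Gangal and Ranade [GR08] obtained $2-7/(3m+1)$ for $m\ge4$. All three ratios have the form $2-\Theta(1/m)$. The first open problem of Schuurman and Woeginger [SW99] asks for a ratio $2-\delta$, even with a running time exponential in $m$. Svensson [Sve10] ruled out such a ratio in polynomial time, assuming a variant of the Unique Games Conjecture due to Bansal and Khot [BK09].

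Much more is known when $m$ is a constant. Levey and Rothvoss [LR16] gave an approximation scheme, which was made faster by Garg [Gar18] and Li [Li21] and simpler by Das and Wiese [DW22]. Li's scheme runs in time $n^{O((m^4/\epsilon^3)\log^3\log n)}$. Nederlof, Swennenhuis and Węgrzycki [NSW25] solved the problem exactly in time $(1+n/m)^{O(\sqrt{nm})}$. In 2026, a manuscript by OpenAI [OAI26] gave an exact polynomial-time algorithm for $m=3$, and Jansen [Jan26] gave one for every fixed $m$, with running time $n^{O(m^2)}$.

All these running times have $m$ in the exponent of $n$. For exact algorithms this is expected, since the problem is W[2]-hard with parameter $m$ [BF95]. Two questions remain. Can the factor $2$ be beaten by a constant in time $f(m)\cdot n^{O(1)}$? Can the term $\Theta(1/m)$ be improved in polynomial time when $m$ is part of the input? We answer both positively. Throughout, the constants hidden in asymptotic notation are absolute.

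**Theorem 1.1.** *For every integer $1\le k\le m/3$, there is a deterministic $(2-2^{-24}k/m)$-approximation for $P|\mathrm{prec},p_j=1|C_{\max}$ with running time $2^{O(k)}n^{O(1)}$. In particular, there is a $(2-2^{-27})$-approximation with running time $2^{O(m)}n^{O(1)}$.*

Under Svensson's assumption, the factor $2^{O(m)}$ cannot be replaced by a polynomial. Taking $k$ to be about $\min\{m/3,\log n\}$ gives the ratio $2-\Omega(\min\{1,(\log n)/m\})$ in deterministic polynomial time. With semidefinite programming, we improve the second-order term by a power of $m$.

**Theorem 1.2.** *There are a constant $\alpha>0$ and a randomized polynomial-time algorithm for $P|\mathrm{prec},p_j=1|C_{\max}$ that, with high probability, achieves ratio $2-\Omega(1/m^{1-\alpha})$.*

**Corollary 1.3.** *Both theorems hold for preemptive jobs of arbitrary sizes, that is, for $P|\mathrm{prec},\mathrm{pmtn}|C_{\max}$, with half the improvement over $2$.*

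The constants are tiny, and we have not tried to optimize them. Our results do not cover non-preemptive jobs of arbitrary sizes.

### 1.1 Overview of Graham, Levey–Rothvoss and Li

Let $H$ be the number of jobs in a longest chain, and let $V=n/m$. Graham's schedule has makespan at most $H+V$, and each term is a lower bound on the optimum. These lower bounds cannot prove our theorems. If groups of $m+1$ jobs are placed in series, then the optimum is $2H$, while $V=(1+1/m)H$.

Levey and Rothvoss work recursively on a dyadic tree of time intervals. In each interval they break up the long chains by conditioning in an LP hierarchy. Li replaces the conditioning by a binary guess: does the optimum run the middle job of a long chain in the left half of the interval or in the right half? An interval may contain about $m$ long chains, and the guesses accumulate over about $\log n$ levels of recursion. This puts $m$ in the exponent of $n$.

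We borrow Li's guessing step (Algorithm 1), but we never nest it.

### 1.2 Our Techniques

We group the jobs into *levels* by their earliest possible slots. The *delay* of a job is the number of slots by which a fixed optimum schedule postpones it. A *window* is a range of consecutive levels. We improve on Graham's bound in two kinds of windows.

In an *inverted* window, many early jobs have much larger delay than many later jobs. No nearly tight chain can lead from the first group to the second, so the two groups can be shifted relative to each other. A shift by $g$ slots costs $g$. It then saves $g$ twice, because each group can fill idle machines next to the chains of the other. We need to identify only a small part of one group, and $k$ binary guesses suffice for this.

In a *flat* window, many jobs have exactly the same delay. The optimum then runs most of some level in a single slot. We look for the few jobs that have to leave that level.

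Our structure theorem says that such windows contain a constant fraction of all jobs. Otherwise, the typical delay would grow at a constant rate from left to right, and the optimum would be noticeably longer than $H$. The proof adapts the majority argument used to test monotonicity of sequences [EKK+00, ACCL07]. Inverted windows resemble the splittable intervals of [BCLW19]. The additional difficulty here is that a single level may contain a huge number of jobs, so each location has its own smallest meaningful scale.

Since the windows are disjoint, we handle each one separately and combine them by a one-dimensional dynamic program.

## 2 Preliminaries

We may assume $m\le n$. For $X\subseteq J$, let $h(X)$ be the number of jobs in a longest chain in $X$, and let $\mathrm{vol}(X)=|X|/m$ be the *volume* of $X$. Thus $H=h(J)$ and $V=\mathrm{vol}(J)$.

**Levels and Delays.** Let $x_j$ be the number of jobs in a longest chain ending at $j$. The *levels* are the nonempty antichains $L_t=\{j:x_j=t\}$ for $1\le t\le H$.

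For the analysis, fix an optimum schedule. Let $T$ be its makespan and $y_j$ the slot of job $j$. The *delay* of $j$ is $d_j=y_j-x_j\ge0$. By the reduction in Appendix A, we may assume
$$V\ge2^{12}\qquad\text{and}\qquad d_j\le2^{-11}V\quad\text{for all }j\in J.\tag{1}$$

**Windows and Savings.** For $0\le a<b\le H$, the *window* $(a,b]$ has the job set $J(a,b]=L_{a+1}\cup\dots\cup L_b$. A schedule of these jobs *saves* $\sigma$ if its makespan is at most
$$b-a+\mathrm{vol}(J(a,b])-\sigma.$$
Let $r_t\in\{1,\dots,m\}$ be congruent to $|L_t|$ modulo $m$. Level $t$ alone takes $1+(|L_t|-r_t)/m$ slots. Hence the *level-by-level* schedule of a window saves $\sum_{a<t\le b}r_t/m\ge0$.

**Gaps.** If $u\preceq v$, let $\mathrm{gap}(u,v)$ be the least number of levels between $x_u$ and $x_v$ that a chain from $u$ to $v$ misses. Otherwise let $\mathrm{gap}(u,v)=\infty$. Gaps are computable in polynomial time. A chain that misses $g$ levels has $x_v-x_u+1-g$ jobs, so
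$$\mathrm{gap}(u,v)\ge d_u-d_v.\tag{2}$$

Reversing the precedence order, the levels and the optimum schedule preserves gaps and savings, and replaces $d$ by a constant minus $d$. Arguments "by symmetry" refer to this reversal.

### 2.1 A Helper Lemma

The following refinement of Graham's bound is proved in Appendix B, using the critical path rule of Hu [Hu61].

**Lemma 2.1.** *Let $X\subseteq J$ with $h(X)\le\tau$, and let $g\ge1$ be an integer. Suppose that at least $gm$ jobs of $X$ lie on no chain in $X$ with more than $\tau-g$ jobs. Then we can find in polynomial time a schedule of $X$ with makespan at most $\tau+\mathrm{vol}(X)-g$.*

### 2.2 Organization of the Paper

Section 3 defines inverted and flat windows and proves the structure theorem. Section 4 shows how two loosely connected sets of jobs yield a saving. Section 5 schedules the two kinds of windows, and Section 6 completes the proof of Theorem 1.1. Appendix C proves Theorem 1.2 by replacing one subroutine.

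## 3 Useful Windows from the Optimum Schedule

The objects in this section depend on the optimum schedule and are used only in the analysis.

**Definition 3.1.** Let $\Delta\ge1$ be an integer. A window $(a,b]$ is *inverted with width $\Delta$* if its volume is at most $2^{18}\Delta$ and there are

- indices $a\le t_0<t_1<t_2<t_3\le b$ with $t_i=t_0+i\Delta$, and
- sets $\mathsf{High}\subseteq J(a,t_0]$ and $\mathsf{Low}\subseteq J(t_3,b]$ of at least $\Delta m$ jobs each,

such that $d_u-d_v\ge3\Delta-2$ for all $u\in\mathsf{High}$ and $v\in\mathsf{Low}$.

**Definition 3.2.** A window is *flat* if its volume is at most $64$ and at least $17m$ of its jobs have the same delay. A window is *useful* if it is inverted or flat.

**Theorem 3.3.** *There are pairwise disjoint useful windows of total volume at least $V/4$.*

### 3.1 Local Scales

Lay the jobs out on $[0,V]$ in order of level, giving each a segment of length $1/m$. Let $d(q)$ be the delay of the job at position $q$. Each level and each window occupies an interval whose length is its volume. A set of positions of measure $\Delta$ overlaps at least $\Delta m$ jobs. Only overlaps of positive length count.

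An interval $I\subseteq[0,V]$ is *crowded* if it overlaps at most $|I|/4$ levels. A *radius* is one of the numbers $16,32,64,\dots$. The *flanks* of a point $p$ at radius $r$ are those of the intervals $[p-2r,p-r]$ and $[p+r,p+2r]$ that lie in $[0,V]$. Let $R(p)$ be the least radius such that $p$ has no crowded flank at any radius $r\ge R(p)$.

**Observation 3.4.** *Let $r\ge R(p)$ be a radius.*

*(a) Each flank of $p$ at radius $r$ contains at least $r/4-1\ge3$ whole levels.*

*(b) Some window of volume at most $4r$ contains $[p-r,p+r]\cap[0,V]$.*

*Proof.* Such a flank overlaps at least $r/4+1$ levels, and it contains all but the first and the last. This proves (a). For (b), on each side of $p$ end the window at a level boundary inside the flank. If that flank does not exist, end it at the endpoint of $[0,V]$. ∎

### 3.2 Growth of the Delay at Uncovered Points

Let $\mathcal Z$ be the set of points in $[16,V-16]$ that lie in no useful window. Near each such point, the delays are spread out.

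**Claim 3.5.** *Let $p\in\mathcal Z$ and $R=R(p)$. There are integers $\ell_p,u_p$ with $u_p-\ell_p\ge R/16$ such that the sets $\{q:d(q)\le\ell_p\}$ and $\{q:d(q)\ge u_p\}$ each have measure at least $R/16$ within $[p-R,p+R]$.*

*Proof.* If $R>16$, let $I$ be a crowded flank of $p$ at radius $R/2$, which exists by the minimality of $R$. If $R=16$, let $I=[p-16,p+16]$. In both cases $I\subseteq[p-R,p+R]$.

Choose $\ell_p$ least and $u_p$ largest such that the two sets have measure at least $R/16$ within $I$. Then the set $M=\{q\in I:\ell_p\le d(q)\le u_p\}$ has measure more than $|I|-R/8$.

Suppose $R>16$. The jobs overlapping $M$ lie in at most $R/8$ consecutive levels. The optimum therefore runs them in at most $u_p-\ell_p+R/8$ slots. A slot holds volume at most $1$, and $M$ has measure more than $3R/8$. So $u_p-\ell_p>R/4$.

Suppose $R=16$. Then $M$ has measure more than $30$. If $u_p=\ell_p$, the window given by Observation 3.4(b) with $r=16$ is flat and contains $p$. This contradicts $p\in\mathcal Z$, so $u_p-\ell_p\ge1=R/16$. ∎

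We now add a small slope to the delays. For $p\in\mathcal Z$ and $R=R(p)$, define
$$e(q)=d(q)+2^{-11}q,\qquad A_p=\ell_p+2^{-11}(p+R),\qquad B_p=u_p+2^{-11}(p-R).$$
By Claim 3.5, the sets $\{e\le A_p\}$ and $\{e\ge B_p\}$ each have measure at least $R/16$ within $[p-R,p+R]$. Moreover,
$$B_p-A_p\ge R/16-R/2^{10}\ge R/17.\tag{3}$$

**Claim 3.6.** *Let $p\in\mathcal Z$ and $w\ge8R(p)$. If $p+w\le V$, then $e<B_p$ on less than half of $[p,p+w]$. If $p-w\ge0$, then $e>A_p$ on less than half of $[p-w,p]$.*

*Proof.* By symmetry it suffices to prove the first statement. Write $R=R(p)$. Suppose the statement fails, and take the least $w\ge8R$ for which it does; this exists by continuity. Let $r$ be the radius with $w/16<r\le w/8$, so that $r\ge R$. Put $\Delta=\lceil r/2^{12}\rceil$ and
$$\mathcal H=\{q\in[p-r,p+r]:e(q)\ge B_p\},\qquad \mathcal L=\{q\in[p+3r,p+w]:e(q)<B_p\}.$$

Both sets have measure at least $\Delta$:

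- The measure of $\mathcal L$ is at least $w/2-3r\ge r$.
- If $r\ge8R$, the measure of $\mathcal H$ exceeds $r/2$ by the minimality of $w$.
- If $r\le4R$, the measure of $\mathcal H$ is at least $R/16\ge\max\{1,r/64\}$.

For $q\in\mathcal H$ and $q'\in\mathcal L$ we have $d(q)-d(q')>2^{-11}(q'-q)\ge r/2^{10}$. If $r\le2^{12}$, then $\Delta=1$, and the difference is at least $1$ because it is an integer. Otherwise it exceeds $4\Delta$. In both cases it is at least $3\Delta-2$.

By Observation 3.4(a), the flank $[p+r,p+2r]$ contains at least $r/4-1\ge3\Delta$ whole levels. They come after the jobs overlapping $\mathcal H$ and before the jobs overlapping $\mathcal L$. Observation 3.4(b) with radius $16r$ gives a window of volume at most $64r\le2^{18}\Delta$ that contains $p$, $\mathcal H$ and $\mathcal L$. This window is inverted with width $\Delta$, contradicting $p\in\mathcal Z$. ∎

### 3.3 Proof of Theorem 3.3

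Select points of $\mathcal Z$ greedily. At each step, consider the points whose distance from every selected point $p$ is at least $8R(p)$, and select one with the largest value of $R$. The process stops, since selected points are at least $128$ apart. Let $p_1<\dots<p_s$ be the selected points. Then $\mathcal Z$ has measure at most $16\sum_iR(p_i)$, and
$$p_{i+1}-p_i\ge8\max\{R(p_i),R(p_{i+1})\}.$$

Apply Claim 3.6 to the interval $[p_i,p_{i+1}]$ from both ends. It gives a point $q$ with $B_{p_i}\le e(q)\le A_{p_{i+1}}$. So the intervals $[A_{p_i},B_{p_i}]$ have disjoint interiors. They all lie between $\inf e$ and $\sup e$. By (3) and (1),
$$\frac1{17}\sum_iR(p_i)\le\sup e-\inf e\le\max_jd_j+2^{-11}V\le2^{-10}V.$$
Hence $\mathcal Z$ has measure at most $272V/1024$. As $V\ge2^{12}$, the useful windows cover measure at least $V-32-272V/1024\ge V/2$.

Take a minimal family of useful windows with the same union, ordered from left to right. The odd-numbered windows are pairwise disjoint, and so are the even-numbered ones. One of these two families has total volume at least $V/4$. ∎

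## 4 Converting Free Pairs to Schedules

**Definition 4.1.** Let $g\ge1$ be an integer. A pair $(S_1,S_2)$ of job sets is *$g$-free* in the window $(a,b]$ if

- $S_1\subseteq J(a,s]$ and $S_2\subseteq J(s+g,b]$ for some $s$, and
- $\mathrm{gap}(u,v)\ge g$ for all $u\in S_1$ and $v\in S_2$.

This condition can be checked without knowing the optimum. A $g$-free pair is also $g'$-free for $1\le g'\le g$.

**Lemma 4.2.** *Given a $g$-free pair with $|S_1|,|S_2|\ge N$, we can find in polynomial time a schedule of the window that saves $\frac12\min\{g,N/m\}$.*

*Proof.* Call an integer function $z$ on the jobs of the window a *labeling* if $z_u<z_v$ whenever $u\prec v$.

*Case 1: $N\ge m$.* Replace $g$ by $\min\{g,\lfloor N/m\rfloor\}$, which is at least half of $\min\{g,N/m\}$. We show how to save $g$. Define
$$z_j=x_j+\max\Big\{0,\ \max_{u\in S_1}\big(g-\mathrm{gap}(u,j)\big)\Big\}.$$
If $j\prec j'$, then $\mathrm{gap}(u,j')\le\mathrm{gap}(u,j)+x_{j'}-x_j-1$, so $z$ is a labeling. It satisfies $x\le z\le x+g$. We have $z=x+g$ on $S_1$ and $z=x$ on $S_2$.

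Let $t=s+g$. Split the window into $X^-=\{j:z_j\le t\}\supseteq S_1$ and $X^+=\{j:z_j>t\}\supseteq S_2$. It is feasible to run $X^-$ before $X^+$.

We have $h(X^-)\le t-a$. A chain in $X^-$ through $u\in S_1$ has at most $x_u-a$ jobs up to and including $u$, and at most $t-z_u$ jobs after $u$. So it has at most $t-a-g$ jobs.

Every job of $X^+$ has $x_j>s$, so $h(X^+)\le b-s$. A chain in $X^+$ through $v\in S_2$ has at most $z_v-t$ jobs up to and including $v$, and at most $b-x_v$ jobs after $v$. So it has at most $b-s-g$ jobs.

Applying Lemma 2.1 to both parts gives total makespan at most
$$(t-a)+(b-s)+\mathrm{vol}(J(a,b])-2g=b-a+\mathrm{vol}(J(a,b])-g.$$

*Case 2: $N<m$.* If $|S_1\cap L_i|\le r_i$ for every level $i$ of the window, then the level-by-level schedule saves $N/m$. The same holds for $S_2$.

Otherwise there are levels $i<i'$ and sets $R_1\subseteq S_1\cap L_i$ and $R_2\subseteq S_2\cap L_{i'}$ with $|R_1|=r_i$ and $|R_2|=r_{i'}$. Call a job $j$ *raised* if

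- $\mathrm{gap}(u,j)=0$ for some $u\in R_1$, or
- $x_j\ge i'$ and $j\notin R_2$.

No job of $R_2$ is raised, since the pair is free. Put $z_j=x_j+1$ for raised jobs and $z_j=x_j$ for the others. If $j$ is raised, then so is every successor of $j$ in the next level. Hence $z$ is a labeling, with values in $\{a+1,\dots,b+1\}$.

Run the classes of equal label one after another. Each class takes at most one slot more than its volume. The classes with labels $i$ and $i'+1$ are $L_i\setminus R_1$ and $L_{i'}\setminus R_2$. Their sizes are multiples of $m$, so they take exactly their volume. The makespan is at most $(b-a+1)-2+\mathrm{vol}(J(a,b])$, which saves $1$. ∎

## 5 Scheduling Useful Windows

Fix an integer $1\le k\le m/3$. To *guess* an object means to try all its possible values and keep the shortest resulting schedule. We apply Lemma 4.2 only to pairs that we have checked to be free, so wrong guesses do no harm. The level-by-level schedule is always a candidate.

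### 5.1 Inverted Windows

Consider a window as in Definition 3.1. Let
$$Y=J(t_1,t_2],\qquad\theta=\max_{v\in\mathsf{Low}}d_v+\Delta-1.$$
Call a job $w\in Y$ *late* if $y_w>t_2+\theta$, and *early* otherwise. Within $Y$, the successors of a late job are late and the predecessors of an early job are early.

**Observation 5.1.** *If $w$ is late and $v\in\mathsf{Low}$, then $\mathrm{gap}(w,v)\ge\Delta$. If $w$ is early and $u\in\mathsf{High}$, then $\mathrm{gap}(u,w)\ge\Delta$.*

*Proof.* A late job has $d_w\ge\theta+1\ge d_v+\Delta$. An early job has $x_w\ge t_1+1$, and so $d_w\le\theta+\Delta-1\le d_u-\Delta$. Now apply (2). ∎

The *middle job* of a chain with $\ell$ jobs is its $\lceil\ell/2\rceil$-th job. The *lower half* and the *upper half* of the chain both include the middle job, so each has at least $\ell/2$ jobs. The next procedure is Li's push-down step [Li21], stopped after $k$ rounds.

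> **Algorithm 1.**
>
> 1. Set $U\gets Y$, $Y^-\gets\emptyset$ and $Y^+\gets\emptyset$.
> 2. Repeat at most $k$ times, as long as $h(U)>\Delta/2$:
>    - Let $w$ be the middle job of a longest chain in $U$. Guess whether $w$ is early or late.
>    - If early, move $w$ and its predecessors in $U$ to $Y^-$.
>    - If late, move $w$ and its successors in $U$ to $Y^+$.

**Lemma 5.2.** *Given a window, we can find in time $2^{O(k)}n^{O(1)}$ a schedule that saves $k\Delta/(16m)$ if the window is inverted with width $\Delta$.*

*Proof.* Guess $t_0$ and $\Delta$, and run Algorithm 1. With correct guesses, all jobs of $Y^-$ are early and all jobs of $Y^+$ are late. Compute
$$S_1=\{u\in J(a,t_0]:\mathrm{gap}(u,w)\ge\Delta\text{ for all }w\in Y^-\},$$
$$S_2=\{v\in J(t_3,b]:\mathrm{gap}(w,v)\ge\Delta\text{ for all }w\in Y^+\}.$$
By Observation 5.1, $S_1\supseteq\mathsf{High}$ and $S_2\supseteq\mathsf{Low}$. So each has at least $\Delta m$ jobs.

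Suppose first that the algorithm ends with $h(U)\le\Delta/2$. We claim that $(S_1,S_2)$ is $\lceil\Delta/2\rceil$-free. Consider a chain from $S_1$ to $S_2$ that misses fewer than $\lceil\Delta/2\rceil$ levels. By the definition of $S_1$ and $S_2$, it avoids $Y^-\cup Y^+$. It has more than $\lfloor\Delta/2\rfloor$ jobs in $Y$, all of them in $U$, which is impossible. So Lemma 4.2 saves $\Delta/4$.

Otherwise the algorithm performs $k$ rounds, each of which moves more than $\Delta/4$ jobs. One of $Y^-$ and $Y^+$ then has at least $k\Delta/8$ jobs. Both $(S_1,Y^-)$ and $(Y^+,S_2)$ are $\Delta$-free. Lemma 4.2, applied to one of them, saves $k\Delta/(16m)$. ∎

### 5.2 Flat Windows

**Lemma 5.3.** *Given a window, we can find in time $2^{O(k)}n^{O(1)}$ a schedule that saves $k/(2m)$ if the window is flat. If $k\le\sqrt m$, the running time is $n^{O(1)}$.*

*Proof.* We may assume that the window $(a,b]$ has volume at most $64$. Let $\theta$ be a delay shared by at least $17m$ of its jobs, and call the jobs with this delay *steady*. The steady jobs of one level share a slot in the optimum. Hence each level has at most $m$ of them.

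*Choosing a level.* Take the shortest prefix of the levels containing $7m$ steady jobs. Then take the shortest following range of levels containing $m$ steady jobs. These two ranges contain fewer than $8m$ and $2m$ steady jobs respectively, so more than $7m$ remain after them.

If every level of the second range has at most $m$ jobs, the level-by-level schedule saves $1$. Otherwise we guess a level $t$ with $|L_t|>m$ that has at least $7m$ steady jobs on each side.

*Jobs of $L_t$ with delay above $\theta$.* Let $Q=\{u\in L_t:d_u>\theta\}$. Let $t'$ be least such that $Z=J(t+1,t']$ has at least $3m$ jobs. The levels $t+1,\dots,t'+1$ contain fewer than $6m$ steady jobs. So $J(t'+1,b]$ contains at least $m$ steady jobs. For $G\subseteq L_t$, define
$$\Gamma(G)=\{v\in Z:\mathrm{gap}(u,v)=0\text{ for some }u\in G\}.$$

Start from $G=\emptyset$. While $|\Gamma(G)|<k$ and some $u\in Q$ would add more than $m/k$ new jobs to $\Gamma(G)$, add $u$ to $G$. At the end, $|G|\le\lceil k^2/m\rceil$. The algorithm guesses this set $G$.

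Suppose $|\Gamma(G)|\ge k$. By (2), every job of $\Gamma(G)$ has delay above $\theta$, and therefore has positive gap to every steady job. Let $S_2$ consist of the jobs of $J(t'+1,b]$ with positive gap from all of $\Gamma(G)$. Then $|S_2|\ge m$, and $(\Gamma(G),S_2)$ is $1$-free. Lemma 4.2 saves $k/(2m)$.

Suppose instead that $|\Gamma(G)|<k$. Compute
$$F=\{u\in L_t:|\Gamma(\{u\})\setminus\Gamma(G)|\le m/k\}.$$
By the stopping rule, $F\supseteq Q$. Every $S\subseteq F$ with $|S|\le k$ has $|\Gamma(S)|\le k+m\le2m$, and hence $|Z\setminus\Gamma(S)|\ge m$. If $|F|\ge k$, choose any $S\subseteq F$ of size $k$. The pair $(S,Z\setminus\Gamma(S))$ is $1$-free, and again we save $k/(2m)$.

In the remaining case we have a set $F$ with $Q\subseteq F\subseteq L_t$ and $|F|<k$. At least $m$ jobs of $J(t,b]$ have positive gap from all of $F$.

*Jobs of $L_t$ with delay below $\theta$.* By symmetry, either we save $k/(2m)$, or we find a set $F'\subseteq L_t$ with $|F'|<k$ that contains all these jobs. In the latter case, at least $m$ jobs of $J(a,t-1]$ have positive gap to all of $F'$.

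*Combining the two sides.* Run the following three sets in order:
$$X^-=J(a,t-1]\cup F',\qquad X^0=L_t\setminus(F\cup F'),\qquad X^+=(F\setminus F')\cup J(t,b].$$
All jobs of $X^0$ are steady, so $X^0$ takes one slot. Also $|X^0|>m-2k\ge k$.

We have $h(X^+)\le b-t+1$. A chain in $X^+$ with that many jobs starts in $F$ and misses no level. So at least $m$ jobs lie on no such chain. By Lemma 2.1 with $g=1$, the set $X^+$ takes at most $b-t+\mathrm{vol}(X^+)$ slots. Likewise, $X^-$ takes at most $t-a-1+\mathrm{vol}(X^-)$ slots. The total is at most
$$b-a+\mathrm{vol}(J(a,b])-|X^0|/m,$$
which saves $k/m$.

*Running time.* Besides $t$, we guess two subsets of $L_t$ of size at most $q=\lceil k^2/m\rceil$. Since $|L_t|\le64m$, each has at most $(64\mathrm{e}m/q)^q$ possibilities. If $k\le\sqrt m$, then $q=1$. Otherwise the logarithm of this number is at most
$$2k\cdot\frac km\ln\Big(64\mathrm{e}\frac{m^2}{k^2}\Big)=O(k).\qquad∎$$

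## 6 The Main Algorithm

> **Algorithm 2.**
>
> 1. For every window $(a,b]$, run the procedures of Lemmas 5.2 and 5.3. Let $c(a,b)$ be the least makespan found.
> 2. Set $f(0)=0$. For $b=1,\dots,H$, set $f(b)=\min_{0\le a<b}\{f(a)+c(a,b)\}$.
> 3. Concatenate the window schedules that attain $f(H)$.

### 6.1 Analysis of Correctness

No job precedes a job of a lower level, so the output is feasible. Every window receives a schedule with nonnegative saving. In particular, $f(H)\le H+V$ on every instance.

An inverted window of width $\Delta$ has volume at most $2^{18}\Delta$, and a flat window has volume at most $64$. By Lemmas 5.2 and 5.3, every useful window therefore saves $2^{-22}k/m$ times its volume. Complete the windows of Theorem 3.3 to a partition of the levels. Since $H,V\le T$, this gives
$$f(H)\le H+V-2^{-22}\frac km\cdot\frac V4\le\Big(2-2^{-24}\frac km\Big)T.\tag{4}$$

### 6.2 Analysis of Running Time

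There are $O(n^2)$ windows, and each takes time $2^{O(k)}n^{O(1)}$. The dynamic program takes polynomial time.

**Wrapping Up.** Together with Appendix A, inequality (4) proves the first statement of Theorem 1.1. For the second statement, take $k=\lfloor m/3\rfloor\ge m/5$ when $m\ge3$, and use Graham's algorithm when $m\le2$.

## A Simple Transformations

**Assumption (1).** Let the original instance have optimum $T_0$ and longest chain $H_0$. We run the algorithm on $2^{13}$ copies of it placed in series, so that every job of one copy precedes every job of the next. Different copies use different slots. Thus the shortest of the resulting schedules of a single copy has at least as good an approximation ratio as the whole schedule.

Let $H,V,T$ refer to the new instance, so $T=2^{13}T_0$ and $H=2^{13}H_0$. If $H\le(1-2^{-13})T$ or $V\le T/2$, then the bound $H+V$ already gives ratio $2-2^{-13}$.

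Otherwise $V>T/2\ge2^{12}$. Take the optimum schedule that repeats an optimum schedule of the original instance. A job in a copy with $i$ earlier copies has delay at most
$$i(T_0-H_0)+T_0\le(T-H)+2^{-13}T\le2^{-12}T\le2^{-11}V.$$

**Proof of Corollary 1.3.** Let the jobs have sizes $p_j>0$, and let $T$ be the preemptive optimum. For $\epsilon>0$, put $\mu=\epsilon\sum_jp_j/(2mn^2)$, so that $\mu\le\epsilon T/(2n^2)$. Replace each job $j$ by a chain of $\lceil p_j/\mu\rceil$ unit jobs. This creates $O(mn^2/\epsilon)$ jobs. A schedule of the new instance with makespan $M$ gives a preemptive schedule with makespan at most $\mu M$.

Conversely, cut an optimum preemptive schedule at its at most $n$ completion times. The jobs running in one piece are pairwise incomparable. In a piece of length $\ell$, round each job's processing up to a multiple of $\mu$. McNaughton's wrap-around rule [McN59] packs these amounts into at most $\ell/\mu+n+1$ slots, with no job appearing twice in a slot. So the new optimum is at most $T/\mu+2n^2\le(1+\epsilon)T/\mu$.

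If the unit-job algorithm has ratio $2-\sigma$, taking $\epsilon=\sigma/4$ gives ratio $2-\sigma/2$. In both theorems $\sigma=\Omega(1/m)$, so the new instance has polynomial size. ∎

## B Proof of the Helper Lemma

*Proof of Lemma 2.1.* Let $S$ be a set of $gm$ jobs as in the statement. For $j\in X$, let $e_j$ and $f_j$ be the numbers of jobs in a longest chain in $X$ ending at $j$ and starting at $j$, respectively. In each slot, run as many available jobs as possible, preferring larger $f_j$.

Let $\phi$ be the largest value of $f$ among the unscheduled jobs. All unscheduled jobs with $f_j=\phi$ are available. So each slot either decreases $\phi$, or is filled by $m$ jobs with $f_j=\phi$ and leaves $\phi$ unchanged. Call a slot of the second kind *stalled*. At most $\tau$ slots are not stalled.

If no job of $S$ runs in a stalled slot, then there are at most $\mathrm{vol}(X)-g$ stalled slots, and we are done.

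Otherwise let $j\in S$ run in a stalled slot. We count the slots with fewer than $m$ jobs. Such a slot runs every available job, so it increases the least value of $e$ among the unscheduled jobs. Hence at most $e_j-1$ of these slots come before $j$. They are not stalled, and $\phi=f_j$ when $j$ runs, so at most $f_j$ of them come after $j$. Their number is at most $e_j+f_j-1\le\tau-g$. There are at most $\mathrm{vol}(X)$ full slots. ∎

## C Polynomial Running Time via Semidefinite Programming

For $k\le\sqrt m$, the only step of Algorithm 2 that is not polynomial is Lemma 5.2. We replace it by a randomized procedure that works for $k=\Theta(m^\alpha)$.

### C.1 Satisfying Conjunctions

The next lemma uses a relaxation in the style of [CMM09] and a Gaussian threshold analysis in the style of [KMS98].

**Lemma C.1.** *For every $\beta\in(0,1]$ there are constants $C\ge1$ and $M_0$ with the following property. Consider a list of conjunctions of literals over $M\ge M_0$ Boolean variables. Suppose that some assignment with at least $M/2$ true variables satisfies at least a $\beta$ fraction of the list. Then a randomized polynomial-time algorithm finds, with probability at least $1/2$, an assignment that has at least $\sqrt M$ true variables and satisfies at least an $M^{-C}$ fraction of the list.*

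*Proof.* Introduce a unit vector $\mathbf z_i$ for each variable, and a vector $\mathbf t$ with $\|\mathbf t\|\le1$ for each conjunction. We require:

- $\mathbf z_i\cdot\mathbf t=\|\mathbf t\|^2$ if variable $i$ occurs positively in the conjunction, and $\mathbf z_i\cdot\mathbf t=-\|\mathbf t\|^2$ if it occurs negatively;
- $\sum_i\mathbf z_i\cdot\mathbf t\ge0$ for each conjunction;
- the average of $\|\mathbf t\|^2$ over the list is at least $\beta$.

This semidefinite program is feasible in one dimension. Set $\mathbf z_i=\pm1$ according to the promised assignment, and set $\mathbf t=1$ for the satisfied conjunctions and $\mathbf t=0$ for the others. We treat the computed solution as exact; the estimates below have room for inverse-polynomial numerical errors.

Draw a standard Gaussian vector $\mathbf g$, and make variable $i$ true if $\mathbf z_i\cdot\mathbf g>0$.

At least a $\beta/2$ fraction of the conjunctions have $\|\mathbf t\|^2\ge\beta/2$. Fix one of them, and put
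$$\rho_i=\frac{\mathbf z_i\cdot\mathbf t}{\|\mathbf t\|},\qquad\xi=\frac{\mathbf g\cdot\mathbf t}{\|\mathbf t\|},\qquad\gamma=\sqrt{\frac4\beta\ln(14M)}.$$
The event $\xi\in[\gamma,\gamma+1]$ has probability $M^{-O(1/\beta)}$. Condition on any such value of $\xi$. Then $\mathbf z_i\cdot\mathbf g$ is Gaussian with mean $\rho_i\xi$ and variance $1-\rho_i^2$. Each literal of the conjunction fails with probability at most $\exp(-\beta\gamma^2/4)=1/(14M)$. So the conjunction fails with probability at most $1/14$.

Let $\eta=1/(2\gamma+2)$. Since $\sum_i\rho_i\ge0$ and $\rho_i\le1$, at least an $\eta/2$ fraction of the variables have $\rho_i\ge-\eta$. For such a variable, either the mean is nonnegative, or it is at least $-1/2$ and the standard deviation is at least $1/2$. The variable is therefore true with probability at least $1/7$. With probability at least $1/14$, it is true and the conjunction holds.

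Let $\varphi$ be the fraction of true variables. We have shown that the conditional expectation of $\varphi$ times the indicator of the conjunction is at least $\eta/28$. So, with conditional probability at least $\eta/56$, the conjunction holds and $\varphi\ge\eta/56$. For large $M_0$ we have $\eta/56\ge M^{-1/2}$.

Now average over the list. For a suitable constant $C$, the satisfied fraction, counted as $0$ when $\varphi<M^{-1/2}$, has expectation at least $2M^{-C}$. A single trial thus succeeds with probability at least $M^{-C}$. Perform $\lceil M^C\rceil$ trials. ∎

### C.2 Inverted Windows

Take $C$ and $M_0$ from Lemma C.1 with $\beta=2^{-36}$, and set
$$K=\lfloor m^{1/(3C+1)}\rfloor,\qquad k=\lfloor\sqrt K\rfloor.$$
Then $K^{-3C}m\ge K$. We assume that $m$ is large enough that $K\ge\max\{2,M_0\}$ and $k\le\min\{\sqrt m,m/3\}$.

**Lemma C.2** (Counterpart of Lemma 5.2). *Given a window, a randomized polynomial-time algorithm finds a schedule that saves $k\Delta/(16m)$ with probability at least $1/2$ if the window is inverted with width $\Delta$.*

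*Proof.* Guess $t_0$ and $\Delta$. We use $Y$ and the early and late jobs from Section 5.1. Since the window has at most $2^{18}\Delta m$ jobs, $\mathsf{High}$ is at least a $2^{-18}$ fraction of $J(a,t_0]$. Likewise, $\mathsf{Low}$ is at least a $2^{-18}$ fraction of $J(t_3,b]$.

Greedily extract from $Y$ disjoint chains of exactly $\lceil\Delta/4\rceil$ jobs. Stop when there are $K$ chains or no further such chain exists.

*Case 1: there are $K$ chains.* By symmetry, assume that at least $K/2$ of their middle jobs are late; the algorithm tries both directions.

Introduce one variable per chain. For each $v\in J(t_3,b]$, form the following conjunction: a chain's variable is false whenever its upper half contains a job $w$ with $\mathrm{gap}(w,v)<\Delta$.

Consider the assignment that makes a chain true exactly when its middle job is late. By Observation 5.1, it satisfies the conjunctions of all $v\in\mathsf{Low}$. So Lemma C.1 applies.

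In the resulting assignment, let $S_1$ be the union of the upper halves of the true chains. Let $S_2$ be the set of jobs whose conjunctions hold. Then $(S_1,S_2)$ is $\Delta$-free. Moreover,
$$|S_1|\ge\sqrt K\Delta/8\qquad\text{and}\qquad|S_2|\ge K^{-C}\Delta m\ge K\Delta.$$

*Case 2: there are fewer than $K$ chains.* Every chain among the remaining jobs of $Y$ has fewer than $\Delta/4$ jobs. Let $\ell=\lceil\Delta/(4K)\rceil$, and mark every $\ell$-th job of each extracted chain. At most $K$ jobs per chain are marked. Introduce one variable per marked job, and add unused variables to obtain $2K^2$ in total. Define two kinds of requirements:

- A job $u\in J(a,t_0]$ requires the marked job $w$ to be true if some $w'\in Y$ has $w'\preceq w$ and $\mathrm{gap}(u,w')<\Delta$.
- A job $v\in J(t_3,b]$ requires the marked job $w$ to be false if some $w'\in Y$ has $w\preceq w'$ and $\mathrm{gap}(w',v)<\Delta$.

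For each pair $(u,v)$, form the conjunction of the requirements of $u$ and $v$. Consider the assignment that makes exactly the late marked jobs and the unused variables true. By Observation 5.1, it satisfies all pairs in $\mathsf{High}\times\mathsf{Low}$. So Lemma C.1 applies.

In the resulting assignment, let $S_1$ and $S_2$ be the sets of jobs $u$ and $v$ whose requirements hold. The product $S_1\times S_2$ contains at least a $(2K^2)^{-C}\ge K^{-3C}$ fraction of all pairs. Therefore
$$|S_1|,|S_2|\ge K^{-3C}\Delta m\ge K\Delta.$$

We claim that $(S_1,S_2)$ is $\lceil\Delta/2\rceil$-free. Suppose that a chain $P$ from $u\in S_1$ to $v\in S_2$ misses fewer than $\lceil\Delta/2\rceil$ levels. Then every $w'\in P\cap Y$ has $\mathrm{gap}(u,w')<\Delta$ and $\mathrm{gap}(w',v)<\Delta$.

If $P$ shared $\ell$ jobs with an extracted chain, some marked job would lie between the first and the last shared job, inclusively. It would be required to be both true and false. So $P$ shares at most $\ell-1<\Delta/(4K)$ jobs with each extracted chain. It has fewer than $\Delta/4$ other jobs in $Y$. Thus $P$ misses more than $\Delta/2$ levels of $Y$, a contradiction.

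In both cases we have a $\lceil\Delta/2\rceil$-free pair whose sets have at least $k\Delta/8$ jobs each. Lemma 4.2 saves $k\Delta/(16m)$. ∎

**Wrapping Up.** In Algorithm 2, replace Lemma 5.2 by $n$ independent runs of Lemma C.2 for each window. With high probability all useful windows obtain the savings used in Section 6.1, so (4) holds. The running time is polynomial because $k\le\sqrt m$. We have $k=\Theta(m^\alpha)$ with $\alpha=1/(6C+2)$. The values of $m$ excluded above are bounded by an absolute constant, and for them Graham's algorithm suffices. This proves Theorem 1.2.

## D Discussion

We have shown that the factor $2$ can be beaten by a constant in time $2^{O(m)}n^{O(1)}$, and by $\Omega(1/m^{1-\alpha})$ in randomized polynomial time. We do not know the best ratio achievable in time $f(m)\cdot n^{O(1)}$, or whether it can be made arbitrarily close to $1$. The best exponent $\alpha$ is also open.

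It would be interesting to extend the results to non-preemptive jobs of arbitrary sizes. One obstacle is the flat case: a long job that runs across a window cannot be moved out of it by a local change.
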